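# Ground states, free bosons and the rationality of conformal nets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a conformal net is completely rational if and only if the vacuum is its only ground state, and if and only if it has at most countably many irreducible sectors. Nothing is assumed about the index of the sectors. We deduce that every conformal net embeds, on the real line, in finitely many free bosons with background charge tensored with a completely rational net. The main step is that the dual net of any pure ground state is conformal, and splits off a free boson unless the state is the vacuum. We also classify the ground states of the Virasoro nets and show that the dual net of $\mathrm{Vir}_c$, $c>1$, is the U(1)-current net.

## 1. Introduction

A *conformal net* $\mathcal A$ is an irreducible, local, diffeomorphism covariant net of von Neumann algebras on $S^1=\mathbb R\cup\{\infty\}$. It is *completely rational* if it is split and strongly additive and its two-interval inclusion has finite index [KLM].

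Let $\mathfrak A$ be the C\*-algebra generated by the $\mathcal A(I)$, $I\Subset\mathbb R$, and let $\omega$ be the vacuum state. A *ground state* is a locally normal, translation invariant state on $\mathfrak A$ whose GNS translations have positive generator. If $\pi$ is its GNS representation, its *dual net* is the strongly additive Möbius covariant net $\mathcal B$ with these translations and with $\mathcal B(a,\infty)=\bigvee_{I\Subset(a,\infty)}\pi(\mathcal A(I))$ [GLW, Cor. 1.9].

### Previous results

- A completely rational net has finitely many irreducible sectors [KLM]. Longo and Xu [LX] showed that a split conformal net *all of whose irreducible sectors have conjugates* (finite index) is either completely rational or has uncountably many sectors. The split property is automatic [MTW], and so is the trace class condition [HT2]. Strongly rational unitary vertex operator algebras give completely rational nets [OA].
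- Completely rational nets have a unique KMS state at each positive temperature [CLTW]. For ground states, uniqueness was known for loop algebras at the Lie algebra level [T11].
- The net $\mathrm{Vir}_c$, $c>1$, is not strongly additive [BSM]. Tanimoto [T18] constructed ground states of the U(1)-current net and of $\mathrm{Vir}_c$, $c\ge1$. He asked for a classification, and whether the dual nets are new, conformal or split. Conformal covariance of the dual net was open even for the vacuum of $\mathrm{Vir}_c$.

To my knowledge, no structure theorem for general non-rational conformal nets was known.

### New results

Let $\mathcal F_d$ be the $d$-fold tensor power of the U(1)-current net. Its currents $J_u$, $u\in\mathbb R^d$, have $J_u(1)=0$, and together with the stress tensor they satisfy
$$[J_u(f),J_{u'}(g)]=i\langle u,u'\rangle\int fg',\qquad i[T(f),J_u(g)]=-J_u(fg').\tag{1}$$
Let $\mathcal C$ be a conformal net, possibly trivial, and put $\mathcal B=\mathcal F_d\otimes\mathcal C$. For $a\in\mathbb R^d$, the automorphism $\alpha_a$ of $\mathcal B|_{\mathbb R}$ is given on $\mathcal B(I)$ by $\operatorname{Ad}e^{iJ_a(h)}$, where $h(t)=t$ on $I$. It commutes with translations, and
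$$\alpha_aJ_u(f)=J_u(f)+\langle a,u\rangle\int f,\qquad \alpha_aT_{\mathcal B}(f)=T_{\mathcal B}(f)+J_a(f)+\tfrac12|a|^2\int f.$$

A *realization of $\mathcal A$ in $\mathcal B$ with background charge $w\in\mathbb R^d$* is a compatible family of normal unital embeddings $\iota:\mathcal A(I)\to\mathcal B(I)$, $I\Subset\mathbb R$, which commutes with translations, preserves the vacuum state, and satisfies
$$\iota(T_{\mathcal A}(f))=T_{\mathcal B}(f)+J_w(f').$$
The central charges are then related by
$$c_{\mathcal A}=d+c_{\mathcal C}+24\pi|w|^2.\tag{2}$$

**Theorem A.** *For a conformal net $\mathcal A$ the following are equivalent.*

1. *$\mathcal A$ is completely rational.*
2. *$\mathcal A$ has finitely many irreducible sectors.*
3. *$\mathcal A$ has at most countably many irreducible sectors.*
4. *Some point of the unit circle is not the spin $e^{2\pi iL_0}$ of any irreducible sector.*
5. *The vacuum is the only ground state of $\mathcal A$.*

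**Theorem B.** *Every conformal net $\mathcal A$ has a realization in $\mathcal F_d\otimes\mathcal R$ for some $d\geq 0$ and some completely rational conformal net $\mathcal R$. If $\mathcal A$ is strongly additive, then $w=0$, and $\mathcal A$ is a subnet of $\mathcal F_d\otimes\mathcal R$ on the whole circle, with the same stress tensor.*

The central charge of a completely rational conformal net is rational, since it agrees modulo 4 with that of its modular category [KLX, §9]. Hence *every strongly additive conformal net has rational central charge*.

**Theorem C.** *Let $\varphi$ be a pure ground state of $\mathcal A$, with GNS representation $\pi$. Its dual net $\mathcal B$ is conformal. There are a factorization $\mathcal B=\mathcal F_d\otimes\mathcal C$ with $\mathcal C$ conformal and strongly additive, vectors $v,w$ spanning $\mathbb R^d$, and a realization $\iota$ in $\mathcal B$ with background charge $w$, such that*
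$$\pi=\alpha_v\circ\iota.$$
*Here $v=0$ if and only if $\varphi=\omega$. If $\mathcal A$ is strongly additive, then $w=0$. If $\varphi=\omega$ and $\mathcal A$ is not strongly additive, then $w\neq0$.*

Conversely, for any realization, $\omega_{\mathcal B}\circ\alpha_a\circ\iota$ is a pure ground state of energy density $|a|^2/2$. So the construction of [T18] accounts for all pure ground states of all conformal nets.

**Theorem D.** *For $c\ge1$, the net $\mathrm{Vir}_c$ has exactly one pure ground state of each energy density $e\ge0$. Unless $(c,e)=(1,0)$, its dual net is isomorphic to $\mathcal F_1$. The pure ground states of $\mathcal F_1$ are the states $\omega\circ\alpha_q$, $q\in\mathbb R$.*

Sections 3 and 4 show that a nonzero energy density forces the stress tensor to contain a current, a kind of Goldstone boson. Section 6 produces such a ground state from any failure of complete rationality, by putting the gap between two intervals under a piston at constant pressure. Only Section 6 uses the recent results of Henriques and Tener.

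## 2. Conventions and standard facts

The coordinate on $\mathbb R$ is $t=\tan(\theta/2)$. *Intervals* are bounded open intervals of $\mathbb R$, and *arcs* are non-dense open arcs of $S^1$. Test functions are real, $\hat f(p)=\int f(t)e^{ipt}dt$, and the vector field $f(t)\partial_t$ is written $f$. Representations are locally normal and separable. We assume that $\mathcal A$ is nontrivial. The trivial net counts as completely rational.

We use the Reeh–Schlieder and Bisognano–Wichmann theorems and Haag duality [GF]. By the split property [MTW], the vacuum space $\mathcal H$ is separable and the type III factors $\mathcal A(I)$ are injective.

For a Möbius covariant net $\mathcal B$, let $\mathcal B^\infty(I)$ consist of those $y\in\bigcup_{I_0\Subset I}\mathcal B(I_0)$ on which the Möbius group acts smoothly in norm. This is a weakly dense \*-subalgebra of $\mathcal B(I)$, and it preserves the smooth vectors of $L_0$.

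**The stress tensor** [GW, BSM, FH]. The flow of a smooth vector field $f$ on $S^1$ has a self-adjoint generator $T(f)$ with $\omega(T(f))=0$. It is affiliated with $\mathcal A(I)$ if $\operatorname{supp}f\subset I$. The map $f\mapsto T(f)(L_0+1)^{-1}$ is linear and norm continuous. The smooth vectors $\mathcal H^\infty$ of $L_0$ form a core for each $T(f)$, invariant under all $T(f)$ and all diffeomorphisms $U(\gamma)$.

The operator $T(1)$ generates the translations $\tau_s$, and $D=T(t)$ generates the dilations $\delta_s$. Also $L_0=T(F_*)$, where $F_*=(1+t^2)/2$. Put
$$k=\frac c{24\pi},\qquad \sigma(f)=\frac k2\int\frac{f'^2}{f}\,dt\quad(f\ge0).$$
Then
$$i[T(f),T(g)]=T(f'g-fg')+k\int fg''',\tag{3}$$
$$U(\gamma)T(f)U(\gamma)^*=T(\gamma_*f)-k\int\{\gamma,t\}f\,dt,\tag{4}$$
$$T(f)\ge-\sigma(f)>-\infty\qquad(0\le f\in C_c^\infty(\mathbb R)).\tag{5}$$
Here $\{\gamma,t\}$ is the Schwarzian derivative, and (5) is the energy inequality of Fewster and Hollands. For $\gamma\in\mathrm{Diff}_c(\mathbb R)$ and $F>0$ on $\mathbb R$, integration by parts turns (4) into
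$$U(\gamma)T(F)U(\gamma)^*=T(\gamma_*F)+\sigma(\gamma_*F)-\sigma(F),\tag{6}$$
with the difference taken under the integral sign. The use of (6) to derive energy inequalities goes back to Flanagan and to [FH].

**Ground states.** Let $(\pi,\mathcal K,\Omega)$ be the GNS triple of a ground state $\varphi$, with translations $e^{isP}$. Positivity of $P$ implies that $\Omega$ is cyclic for each $\pi(\mathcal A(I))$ and that $e^{isP}\in\pi(\mathfrak A)''$. So $\varphi$ is pure if $\Omega$ is the unique invariant vector. Conversely, if $\varphi$ is pure, locality gives $\pi(\tau_sx)\to\varphi(x)1$ weakly as $s\to\infty$, so $e^{isP}$ tends weakly to the projection onto $\Omega$.

Every ground state is an integral of pure ground states. To see this, decompose $\pi$ over a maximal abelian subalgebra of $\pi(\mathfrak A)'$. By the split property, almost every fibre is irreducible and locally normal [KLM, App. C]. The group $e^{isP}$ and the vector $\Omega$ decompose along with $\pi$.

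## 3. Energy bounds in a ground state

In this section and the next, $\varphi$ is a pure ground state and $T^\pi(f)=\pi(T(f))$ for $f\in C_c^\infty(\mathbb R)$. We first solve the differentiability problem raised in [T18, §5].

**Proposition 3.1.** *We have $\operatorname{dom}P\subset\operatorname{dom}T^\pi(f)$, and $f\mapsto T^\pi(f)(P+1)^{-1}$ is linear and norm continuous. Every core for $P$ is a core for $T^\pi(f)$. The smooth vectors of $P$ are invariant under $T^\pi(f)$, and (3) holds on them.*

*Proof.* Write $Q(\cdot)$ for form domains and $\dotplus$ for form sums.

*Step 1: perturbed Hamiltonians.* For $h\in C_c^\infty(\mathbb R)$, Trotter's formula gives
$$u_h(s):=e^{isT(1+h)}e^{-isT(1)}=\lim_n\prod_{j=0}^{n-1}\tau_{js/n}\big(e^{isT(h)/n}\big).$$
So $u_h$ is a cocycle, and $u_h(s)$ is localized within distance $|s|$ of $\operatorname{supp}h$. Define $H_h$ by $e^{isH_h}=\pi(u_h(s))e^{isP}$. Then $H_0=P$. If $1+h=\gamma_*1$ with $\gamma\in\mathrm{Diff}_c(\mathbb R)$, then (6) gives
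$$H_h+\sigma(1+h)=\pi(U(\gamma))\,P\,\pi(U(\gamma))^*.\tag{7}$$
Such a $\gamma$ exists exactly when $h>-1$ and $\int h/(1+h)=0$.

The Trotter products for $T(1+h)+T(f)$, multiplied by $e^{-isT(1)}$, stay in a fixed local algebra. By local normality,
$$\big(e^{isH_h/n}e^{isT^\pi(f)/n}\big)^n\to e^{isH_{h+f}}\quad\text{strongly}.$$
Suppose that $H_h$ is bounded below and $f\ge0$. After adding constants, these products are contractive holomorphic functions of $s$ in the upper half-plane. By the Poisson formula, $H_{h+f}$ is bounded below and the convergence persists for imaginary $s$. Kato's product formula for arbitrary pairs of positive operators [Kato] identifies the limit, and gives
$$H_{h+f}=H_h\dotplus T^\pi(f).\tag{8}$$

*Step 2: $H_{-f}$ is bounded below if $0\le f<1$.* Choose $0\le g\in C_c^\infty(\mathbb R)$ with $\int g/(1+g)=\int f/(1-f)$, and put $g_r=g(\cdot-r)$. By (7), $H_{-f+g_r}\ge-C$ for large $r$, with $C$ independent of $r$. For fixed $s$ and large $r$ we have $u_{-f+g_r}(s)=u_{-f}(s)\tau_r(u_g(s))$. For $\xi=\pi(x)\Omega$, clustering therefore gives
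$$\langle\xi,e^{isH_{-f+g_r}}\xi\rangle\to\langle\xi,e^{isH_{-f}}\xi\rangle\,\langle\Omega,e^{isH_g}\Omega\rangle.$$
By Lévy's theorem, the convolution of the two spectral measures on the right is supported in $[-C,\infty)$. Fix $\lambda$ in the support of the second measure. Then the first is supported in $[-C-\lambda,\infty)$ for every $x$, which proves the claim.

*Step 3: form bounds.* By (8), $P=H_{-f}\dotplus T^\pi(f)$ for $0\le f<1$. Thus $Q(P)\subset Q(H_{-f})$. By scaling, $Q(P)\subset Q(T^\pi(f))$ and $T^\pi(f)\le C_f(P+1)$ for every $f\ge0$.

Given $h>-1$, choose $0\le f<1$ with $h+f\ge0$. Then $H_h=H_{-f}\dotplus T^\pi(h+f)$, so $Q(P)\subset Q(H_h)$. By (7), $Q(P)$ is invariant under $\pi(U(\gamma))$ for all $\gamma\in\mathrm{Diff}_c(\mathbb R)$. For $f\geq0$, it is therefore a dense subspace of $\mathcal K$, contained in $Q(T^\pi(f))$ and invariant under $e^{isT^\pi(f)}$. Hence it is a form core for $T^\pi(f)$.

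Let $t_f$ be the form of $T^\pi(f)$ on $Q(P)$. The restriction $\pi|_{\mathcal A(I)}$ is unitarily equivalent to the identity representation, where $T(f+g)=T(f)\dotplus T(g)$ for $f,g\geq0$. So $t_f$ is additive and extends linearly to all test functions. Take $\chi\ge0$ equal to 1 on $I$. If $f\in C_c^\infty(I)$ and $\|f\|_{C^1}\le\frac12$, then (5) gives $\pm t_f\le t_\chi+\sigma(\chi\mp f)$. Therefore
$$\pm t_f\le C_I\|f\|_{C^1}(P+1)\qquad(f\in C_c^\infty(I)).$$

*Step 4: operator bounds.* Translation covariance gives $i[P,t_f]=-t_{f'}$ as forms. By the commutator theorem [RS, Thm. X.36′], $t_f$ is the form of an operator $S_f$ on $\operatorname{dom}P$. It is essentially self-adjoint on every core for $P$, and $\|S_f(P+1)^{-1}\|\le C'_I\|f\|_{C^2}$.

For $f\ge0$, the form core property gives $S_f\subset T^\pi(f)$. The same follows for all $f$ by testing against the copy of $\mathcal H^\infty$ supplied by the local unitary equivalence. Smooth vectors of $P$ are invariant because $e^{isP}S_f\xi=S_{f(\cdot-s)}e^{isP}\xi$. Testing against $\mathcal H^\infty$ again gives (3). ∎

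The *energy density* $e$ is now defined by $\langle\Omega,T^\pi(f)\Omega\rangle=e\int f$. We put $\tilde T(f)=T^\pi(f)-e\int f$.

## 4. The dual net: proof of Theorem C

### 4.1. Local vectors

Let $\mathcal B$ be any Möbius covariant net on $\mathcal K$, with unique vacuum $\Omega$ and Möbius representation $V$. Put $\mathcal K(I)=\overline{\mathcal B(I)_{sa}\Omega}$. This space contains $S\Omega$ whenever $S$ is self-adjoint, affiliated with $\mathcal B(I)$ and defined on $\Omega$.

The irreducible Möbius representation of lowest weight $n\ge1$ acts on $\mathfrak h_n=L^2(\mathbb R_+,p^{2n-1}dp/2\pi)$. There $P$ is multiplication by $p$, and $g$ acts on $\hat f$ through $f\mapsto(g'^{\,n-1}f)\circ g^{-1}$.

By Bisognano–Wichmann, the spaces $\mathcal K(I)$ are determined by $V$ and the modular conjugation, which extends $V$ to the reflections. Decomposing this extended representation gives real Hilbert spaces $E_n$ with
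$$\mathcal K=\mathbb C\Omega\oplus\bigoplus_{n\ge1}\mathfrak h_n\otimes_{\mathbb R}E_n.$$
Moreover, $\mathcal K(I)$ is the closed real span of $\Omega$ and the vectors
$$j_n(f,u)=\hat f\otimes u,\qquad f\in C_c^\infty(I),\ u\in E_n$$
(see [GLW, §2] and [Lo]). The maps $j_1$ and $j_2$ extend covariantly to functions and vector fields on $S^1$. They vanish on constants and on Möbius vector fields, respectively.

**Lemma 4.1.** *Let $\eta:C_c^\infty(\mathbb R)\to\Omega^\perp$ be real linear, continuous and translation covariant, with $\eta(f)\in\mathcal K(I)$ whenever $\operatorname{supp}f\subset I$. Let $u_i\in E_{n_i}$ form an orthonormal basis of $\bigoplus E_n$. Then*
$$\eta(f)=\sum_ij_{n_i}(D_if,u_i)$$
*for real differential operators $D_i$ with constant coefficients.*

*Proof.* On $C_c^\infty(I)$, the norm of $\mathfrak h_n$ dominates a multiple of the $L^2$ norm. So the $i$-th component of $\eta(f)$ is the Fourier transform of a real function $D_if\in L^2(I)$. The map $D_i$ is continuous and commutes with translations, so it is convolution with a distribution. The support condition forces this distribution to be supported at $0$. ∎

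If $m_i$ is the symbol of $D_i$, the spectral measure of $P$ in $\eta(f)$ is $|\hat f|^2\varrho\,dp/2\pi$, where
$$\varrho(p)=\sum_i|m_i(p)|^2p^{2n_i-1}.$$

Now let $\mathcal B$ be the dual net of $\varphi$, so that $\pi(\mathcal A(I))\subset\mathcal B(I)$. Apply the lemma to $\eta(f)=\tilde T(f)\Omega$. The expectation of (3) in $\Omega$ gives $\varrho(p)=kp^3+2ep$. Hence $n_i+\deg m_i\le2$ whenever $m_i\ne0$. So there are $\nu\in E_2$ and $v,w\in E_1$ with
$$\tilde T(f)\Omega=j_2(f,\nu)+j_1(f,v)+j_1(f',w),\qquad |v|^2=2e,\quad|\nu|^2+|w|^2=k.\tag{9}$$

Fix $\chi\in C_c^\infty(\mathbb R)$ equal to 1 near $0$, and put $\chi_r=\chi(\cdot/r)$ and $f_r=t\chi_r$. As $r\to\infty$,
$$\tilde T(\chi_r)\Omega\to0\quad\text{and}\quad j_2(f_r,\nu)+j_1(f_r',w)\to0\quad\text{weakly}.\tag{10}$$
Indeed, these vectors are bounded and orthogonal to $\Omega$, and their spectral measures concentrate at $p=0$.

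**Lemma 4.2.** *If $e=0$, then $\varphi=\omega$.*

*Proof.* For $x\in\mathcal A^\infty(I)$ and large $r$ we have $[D,x]=[T(f_r),x]$. By (9) and (10), $T^\pi(f_r)\Omega\to0$ weakly, so $\varphi([D,x])=0$. Thus $\varphi$ is dilation invariant. As $s\to-\infty$, $\delta_s(x)$ stays in a fixed local algebra. It tends weakly to $\omega(x)1$, since $\bigcap_\varepsilon\mathcal A(-\varepsilon,\varepsilon)=\mathbb C$. Local normality gives $\varphi(x)=\omega(x)$. ∎

### 4.2. From vectors to fields

Let $L$ be the conformal Hamiltonian of $\mathcal B$ and $\mathcal K^\infty$ its space of smooth vectors. Call a symmetric operator $S:\mathcal K^\infty\to\mathcal K$ *localized in the arc $I$* if it commutes with $\mathcal B^\infty(I')$. Such an operator is determined by $S\Omega$, because $\mathcal B^\infty(I')\Omega$ is dense. We refer to this fact as *uniqueness*.

**Lemma 4.3.** *There are Möbius covariant fields $T_{\mathcal B}$ and $J_u$, $u\in\operatorname{span}(v,w)$, on $S^1$, with invariant domain $\mathcal K^\infty$, such that*
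$$T_{\mathcal B}(f)\Omega=j_2(f,\nu),\qquad J_u(f)\Omega=j_1(f,u).$$
*For each of these fields $S$, the map $f\mapsto S(f)(L+1)^{-1}$ is linear and norm continuous, and $S(f)$ is essentially self-adjoint. Its closure is affiliated with $\mathcal B(I)$ if $\operatorname{supp}f\subset I$. On $\mathcal K^\infty$,*
$$T^\pi(f)=T_{\mathcal B}(f)+J_w(f')+J_v(f)+\tfrac12|v|^2\int f.\tag{11}$$

*Proof.* Let $f\in C_c^\infty(I)$, and let $g$ be a Möbius map with no pole in $\bar I$. Put
$$S_g(f)=V(g)^*\tilde T(g_*f)V(g).$$
This operator is localized in $I$. By Proposition 3.1 it is $L$-bounded, continuously in $f$. By (9),
$$S_g(f)\Omega=j_2(f,\nu)+j_1(g'f,v)+j_1(f'+fg''/g',w).$$
Take $g_0(t)=2t$, and take $g$ non-affine, so that $g''/g'$ has no zeros. Define successively
$$\begin{aligned}J_v(f)&=S_{g_0}(f)-\tilde T(f),\\ J_w(fg''/g')&=S_g(f)-\tilde T(f)-J_v((g'-1)f),\\ T_{\mathcal B}(f)&=\tilde T(f)-J_v(f)-J_w(f').\end{aligned}$$
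These operators are localized in $I$, take the stated values on $\Omega$, and satisfy (11). Extend them to all test functions on $S^1$ by Möbius transport and partitions of unity. By uniqueness, the extensions are well defined, linear and covariant.

Rotation covariance and the $L$-bounds show that $\mathcal K^\infty$ is invariant and that $i[L,S(f)]=-S(\partial_\theta f)$. The commutator theorem [RS, Thm. X.37] gives essential self-adjointness. Haag duality gives the affiliation. ∎

**Lemma 4.4.** *We have $J_v(1)=0$. For each Möbius vector field $f$, the operator $T_{\mathcal B}(f)$ generates $V(\exp sf)$.*

*Proof.* Let $x\in\mathcal A^\infty(I)$ and $y\in\mathcal B^\infty(I)$. For large $r$ we have $[\tilde T(\chi_r),\pi(x)]=[P,\pi(x)]$. By (11) and locality, $[\tilde T(\chi_r),y]=[T_{\mathcal B}(1)+J_v(1),y]$. So (10) gives the weak limits
$$\tilde T(\chi_r)\pi(x)\Omega\to P\pi(x)\Omega,\qquad \tilde T(\chi_r)y\Omega\to(T_{\mathcal B}(1)+J_v(1))y\Omega.$$
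All these operators are symmetric, and the vectors $\pi(x)\Omega$ are dense. Hence $T_{\mathcal B}(1)+J_v(1)=P$ on the vectors $y\Omega$, and then on $\mathcal K^\infty$.

Dilations rescale $T_{\mathcal B}(1)$ and $P$ but fix $J_v(1)$. So $J_v(1)=0$ and $T_{\mathcal B}(1)=P$. The Möbius conjugates of $\partial_t$ span the Möbius Lie algebra, which finishes the proof. ∎

**Lemma 4.5.** *The net $\mathcal B$ is conformal with stress tensor $T_{\mathcal B}$, and the relations (1) hold.*

*Proof.* We use the Lüscher–Mack argument in its vertex algebra form. The matrix elements of the commutator of two of our fields are distributions supported on the diagonal. By the $L$-bounds, their order is uniformly bounded. So the fields are mutually local in the vertex algebra sense (cf. [CKLW, App. A]). They generate from $\Omega$ a vertex algebra graded by $L$, with weight zero space $\mathbb C\Omega$ [Kac, Thm. 4.5]. In it, the commutator of two fields $a,b$ is determined by the vectors $a_{(j)}b$, $j\ge0$.

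If $a$ is $T_{\mathcal B}$ and $b$ is one of our fields, Lemma 4.4 gives, in the standard normalization,
$$a_{(0)}b=L_{-1}b,\qquad a_{(1)}b=\operatorname{wt}(b)\,b,\qquad a_{(2)}b=0.$$
For states of weight one, skew-symmetry reads $a_{(0)}b=-b_{(0)}a$. Since $v_{(0)}=0$, all zeroth products among $v$ and $w$ vanish. The remaining products have weight at most zero, so they are fixed by the two-point functions. This proves (1), and (3) for $T_{\mathcal B}$ with constant $|\nu|^2$, on the vector $\Omega$. By uniqueness these relations hold on $\mathcal K^\infty$.

By the $L$-bounds, the exponentials of the fields preserve $\mathcal K^\infty$ and the relations exponentiate [TL]. In particular, $T_{\mathcal B}$ integrates to a projective representation of $\mathrm{Diff}_+(S^1)$ extending $V$ [GW, TL]. Flows generate $\mathrm{Diff}_c(I)$, so $V(\gamma)\in\mathcal B(I)$ for $\gamma\in\mathrm{Diff}_c(I)$.

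It remains to check covariance. After composing $\gamma$ with a Möbius map, we may assume $\gamma I=I$. For each arc $\tilde I\Supset I$, $\gamma$ agrees near $\bar I$ with an element of $\mathrm{Diff}_c(\tilde I)$. Hence $\operatorname{Ad}V(\gamma)\mathcal B(I)\subset\bigcap_{\tilde I}\mathcal B(\tilde I)=\mathcal B(I)$. The same applies to $\gamma^{-1}$. ∎

### 4.3. Splitting off the bosons

**Lemma 4.6.** *Let $E\subset\operatorname{span}(v,w)$ be a subspace of dimension $d$ with $J_u(1)=0$ for all $u\in E$. Then $\mathcal B=\mathcal F_d\otimes\mathcal C$, where the $J_u$, $u\in E$, generate $\mathcal F_d$, and $\mathcal C$ is conformal and strongly additive.*

*Proof.* The modes of the $J_u$ form a positive energy Heisenberg representation with vanishing zero modes. So $\mathcal K=\mathcal H_{\mathcal F}\otimes\mathcal K_{\mathcal C}$, with the currents acting irreducibly on the Fock space $\mathcal H_{\mathcal F}$. The operators $V(\gamma)$ and $U_{\mathcal F}(\gamma)\otimes1$ act in the same way on the currents. Hence $V=U_{\mathcal F}\otimes U_{\mathcal C}$.

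Locality of $\mathcal B$ and Haag duality for $\mathcal F_d$ give
$$\mathcal F_d(I)\otimes1\subset\mathcal B(I)\subset\mathcal F_d(I)\,\bar\otimes\,B(\mathcal K_{\mathcal C}).$$
Since $\mathcal F_d(I)$ is a factor, the Ge–Kadison splitting theorem [GK] gives $\mathcal B(I)=\mathcal F_d(I)\bar\otimes\mathcal C(I)$ for a unique von Neumann algebra $\mathcal C(I)$. The axioms of a conformal net and strong additivity pass from $\mathcal B$ to $\mathcal C$. ∎

Apply this lemma to $E=\mathbb Rv$, and define $\iota=\alpha_{-v}\circ\pi$. By (11),
$$\iota(T(f))=T_{\mathcal B}(f)+J_w(f').$$
The state $\omega_{\mathcal B}\circ\iota$ is a ground state with a unique invariant vector and zero energy density. By Lemma 4.2 it equals $\omega$. So $Yx\Omega=\iota(x)\Omega$ defines an isometry $Y:\mathcal H\to\mathcal K$ intertwining translations.

**Lemma 4.7.** *The operator $Z=J_w(1)$ vanishes.*

*Proof.* We first show that $Y$ intertwines dilations. Apply Lemma 4.1 to $\eta(f)=Yj^{\mathcal A}_n(f,u)$, for which $\varrho=|u|^2p^{2n-1}$. Each polynomial $m_i$ satisfies $|m_i(p)|\le|u|p^{n-n_i}$ for all $p>0$. So $m_i$ is a multiple of $p^{n-n_i}$, and it vanishes if $n_i>n$. Thus $\eta(f)$ is a sum of terms $j_m(f^{(n-m)},u')$, each of which has scaling dimension $n$. This proves the claim.

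Let $x\in\mathcal A^\infty(I)$ and $y\in\mathcal B^\infty(I)$, and let $D_{\mathcal B}$ generate the dilations of $\mathcal B$. As in Lemma 4.4, (10) gives the weak limits
$$\iota(T(f_r))\iota(x)\Omega\to YDx\Omega=D_{\mathcal B}\iota(x)\Omega,\qquad \iota(T(f_r))y\Omega\to(D_{\mathcal B}+Z)y\Omega.$$
Hence $\langle Zy\Omega,\iota(x)\Omega\rangle=0$.

The group $e^{isZ}$ fixes $\Omega$ and commutes with the Möbius group and with the currents. It normalizes $\mathcal B(I)$: write it as $e^{isJ_w(h)}e^{isJ_w(1-h)}$, where $h=1$ near $\bar I$ and $h$ is supported in an arbitrary $\tilde I\Supset I$. So it also preserves $\mathcal B^\infty(I)$.

It follows that $\langle e^{isZ}y\Omega,\iota(x)\Omega\rangle$ is constant in $s$, so $e^{isZ}$ fixes $\iota(x)\Omega$. Since $\Omega$ is separating, $\operatorname{Ad}e^{isZ}$ fixes $\iota(x)$. It commutes with $\alpha_v$, so it also fixes $\pi(x)$. The vectors $\pi(x)\Omega$ are dense, so $Z=0$. ∎

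Lemma 4.6 now applies to $E=\operatorname{span}(v,w)$. Thus $\iota$ is a realization and $\pi=\alpha_v\circ\iota$. By (9) and Lemma 4.2, $v=0$ exactly when $\varphi=\omega$.

**Lemma 4.8.** *Consider any realization, and define $Y$ as above.*

*(a) If $\mathcal A$ is strongly additive, then $w=0$.*

*(b) If $w=0$, then $Y$ intertwines the Möbius representations, and $\iota$ extends to a covariant embedding of nets on $S^1$.*

*Proof.* (a) For $y\in\mathcal B(a,b)$, the operator $Y^*yY$ commutes with $\mathcal A(-\infty,a)$ and $\mathcal A(b,\infty)$. By strong additivity and Haag duality, it lies in $\mathcal A(a,b)$. So Lemma 4.1 applies, in the net $\mathcal A$, to $\eta(f)=Y^*J_w(f)\Omega$. Here $\varrho\le|w|^2p$, so $\eta(f)$ has only components of lowest weight one. The vectors $T_{\mathcal A}(f)\Omega$ and $T_{\mathcal B}(f)\Omega$ have only components of lowest weight two. Therefore
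$$0=\langle\eta(f'),T_{\mathcal A}(f)\Omega\rangle=\|J_w(f')\Omega\|^2.$$

(b) Up to phase, $\iota(U_{\mathcal A}(\gamma))=U_{\mathcal B}(\gamma)$ for $\gamma\in\mathrm{Diff}_c(\mathbb R)$. A Möbius map $g$ close to the identity agrees near $\bar I$ with such a $\gamma$. So $YU_{\mathcal A}(g)=U_{\mathcal B}(g)Y$ on the dense set $\mathcal A(I)\Omega$. These maps $g$ generate the Möbius group. Transport $\iota$ to all arcs by Möbius maps. The result is consistent, because $\iota(x)$ is determined by $\iota(x)\Omega=Yx\Omega$. ∎

If $\varphi=\omega$ and $w=0$, then $Y$ is the identity. So $\mathcal A$ and $\mathcal B$ have the same Möbius representation and the same algebra on $\mathbb R_+$. Hence $\mathcal A=\mathcal B$ is strongly additive. This completes the proof of Theorem C. ∎

## 5. A free boson gives a continuum of sectors

In an irreducible representation $\rho$ of $\mathcal A$, the operators $\rho(T(f))$ with $f$ localized are the smeared fields of a positive energy Virasoro representation. The operator $e^{2\pi iL_0^\rho}$ is a scalar, called the *spin* [Ca, DFK, We]. Write $\partial_\theta=f_1+f_2$ with each $f_j$ supported in an arc. By Trotter's formula, the spin is the strong limit
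$$\lim_n\Big(\rho\big(e^{2\pi iT(f_1)/n}\big)\,\rho\big(e^{2\pi iT(f_2)/n}\big)\Big)^n.\tag{12}$$

**Proposition 5.1.** *If $\mathcal A$ has a realization with $d\ge1$, then every point of the unit circle is the spin of an irreducible sector.*

*Proof.* For an arc $I$, choose a diffeomorphism $\gamma$ of $S^1$ that agrees near $\bar I$ with a branch of the angle $\theta:I\to\mathbb R\subset S^1$. For $a\in\mathbb R^d$ put
$$\rho_a|_{\mathcal A(I)}=\operatorname{Ad}U_{\mathcal B}(\gamma)^*\circ\alpha_a\circ\iota\circ\operatorname{Ad}U_{\mathcal A}(\gamma).$$
Two choices of $\gamma$ differ near $\bar I$ by a translation, and $\alpha_a\circ\iota$ commutes with translations. So $\rho_a$ is a well defined representation of $\mathcal A$ on the circle.

The Schwarzian derivative of $\tan(\theta/2)$ is $\frac12$. For a localized function $f$ on $S^1$, (2) and (4) therefore give
$$\rho_a(T(f\partial_\theta))=T_{\mathcal B}(f\partial_\theta)+J_w(\partial_\theta f)+J_a(f)+\tfrac12(|a|^2+|w|^2)\int f\,d\theta.$$
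Summing over a partition of unity gives $L_0^{\mathcal B}+\pi(|a|^2+|w|^2)$. So for $\rho_a$ the limit (12) exists and is the scalar
$$z_a=\exp\big(2\pi^2i(|a|^2+|w|^2)\big).$$
Decompose $\rho_a$ into irreducible representations [KLM, App. C]. By dominated convergence, almost every fibre has spin $z_a$. As $a$ varies, $z_a$ covers the unit circle. ∎

## 6. A unique ground state implies complete rationality

### 6.1. Compactness

We use the following results of Henriques and Tener.

- The operator $r^{L_0}$ is trace class for $0<r<1$ [HT2, Thm. B]. In particular, $L_0$ has compact resolvent.
- Each closed disc $\Delta$ has a vacuum space $\mathcal H(\Delta)$. Inserting local observables along disjoint arcs in $\Delta$ defines vectors $|x_1\cdots x_n\rangle_\Delta\in\mathcal H(\Delta)$. The empty insertion is the vacuum, and an insertion on $\partial\Delta$ acts as the observable itself [HT1, §5].
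- A holomorphic embedding $\Delta_1\sqcup\dots\sqcup\Delta_m\to\Delta$, whose image may touch $\partial\Delta$, induces a bounded operator $\bigotimes_j\mathcal H(\Delta_j)\to\mathcal H(\Delta)$ that transports all insertions [HT2, Thm. A]. For a single Möbius embedding, this is the usual holomorphic extension of the Möbius representation.

**Lemma 6.1.** *Let $\chi\in C_c^\infty(\mathbb R)$ satisfy $0\le\chi\le1$ and $\chi=1$ near $\bar I$. Consider the unit vectors $\xi\in\operatorname{dom}L_0$ with $\langle\xi,T(\chi^2)\xi\rangle\le M$. Their vector states on $\mathcal A(I)$ form a norm precompact set.*

*Proof.* Write $P=T(1)$. We first reduce to a bound on $P$. Choose $g\in C_c^\infty(\mathbb R)$ with $0\le g\le\frac12$, with support disjoint from that of $\chi$, and with $\int g/(1-g)>|\operatorname{supp}\chi|$. For small $\varepsilon>0$ put
$$F=\chi^2+\varepsilon(1-\chi^2-sg).$$
By the intermediate value theorem, we can choose $s\in[0,1]$ so that $\int(\varepsilon/F-1)=0$. Define $\gamma$ by $\gamma'=1/F$ and $\gamma=\mathrm{id}$ near $\bar I$. It is an affine map composed with an element of $\mathrm{Diff}_c(\mathbb R)$, so (6) gives $U(\gamma)^*PU(\gamma)=T(F)+\sigma(F)$. The vector $U(\gamma)\xi$ defines the same state on $\mathcal A(I)$ as $\xi$. For $\varepsilon$ small enough, depending on $\xi$, its expectation of $P$ is at most $M'=M+\sigma(\chi^2)+1$.

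Next we show that $x\mapsto e^{-\beta P}xe^{-\beta P}$ is a compact map on $\mathcal A(I)$ if $\bar I\subset(-\beta,\beta)$. Identify the standard disc with the closed upper half-plane. Then $e^{-\beta P}$ is induced by $z\mapsto z+i\beta$. Let $\Delta_1$ be the image of the standard disc under $z\mapsto z+2i\beta$. Let $\Delta_3\Subset\Delta_2$ be round discs centred at $i\beta$, of radius less than $\beta$, containing $\bar I+i\beta$ in their interiors.

Let $W$ be the bounded operator induced by the embedding of $\Delta_1\sqcup\Delta_2$. With $x$ inserted along $I+i\beta$,
$$e^{-\beta P}xe^{-\beta P}\eta=W\big(\eta\otimes|x\rangle_{\Delta_2}\big).$$
Indeed, for $\eta=y\Omega$ with $y$ local, the two sides have the same insertions. The map $x\mapsto|x\rangle_{\Delta_3}$ is bounded, since it factors through a smaller disc having $I+i\beta$ on its boundary. The embedding $\Delta_3\subset\Delta_2$ induces a compact operator $r^{L_0}$. This proves compactness.

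Let $p_\lambda$ be the spectral projection of $P$ for $[0,\lambda]$. Then $x\mapsto p_\lambda xp_\lambda$ is compact, so the functionals $\langle p_\lambda\xi,\cdot\,p_\lambda\xi\rangle$ with $\|\xi\|\leq1$ form a precompact set. A vector state with $\langle P\rangle\le M'$ lies within $2\sqrt{M'/\lambda}$ of this set. Since $\lambda$ is arbitrary, the lemma follows. ∎

### 6.2. Long chambers produce ground states

Put $I_R=(-R/2,R/2)$. A *chamber of length $R$* is an operator $H=T(G)+X$ on $\mathcal H$ with the following properties.

- $G$ is a strictly positive vector field on $S^1$, equal to 1 on $I_R$.
- $X$ is a self-adjoint element of $\mathcal A(I_R)'$, and $\inf\operatorname{spec}H=0$.
- For all $h\in C_c^\infty(I_R)$ that either satisfy $-1<h\le0$ or have sufficiently small supremum norm,
$$H+T(h)+\sigma(1+h)\ge\int\frac h{1+h}.\tag{13}$$

The field $G$ is conjugate to a multiple of $\partial_\theta$. So $H$ has domain $\operatorname{dom}L_0$ and compact resolvent. Inequality (13) is meant on this domain.

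**Lemma 6.2.** *If there are chambers of arbitrarily large length, then $\mathcal A$ has a ground state other than $\omega$.*

*Proof.* Let $H$ be a chamber and $\xi$ a unit vector with $H\xi=0$. By Trotter's formula, $\operatorname{Ad}e^{isH}=\tau_s$ on $\mathcal A(I)$ whenever $I+[-|s|,|s|]\Subset I_R$. Taking $h=\varepsilon f$ in (13) and letting $\varepsilon\to0$ from both sides gives
$$\langle\xi,T(f)\xi\rangle=\int f.\tag{14}$$

We also need a bound on second moments. Fix $f$, and write it as a difference of nonnegative test functions. By (13) and (5), $\pm T(f)\le C_f(H+1)$ in all sufficiently long chambers, with $C_f$ independent of the chamber. Hence $\|(H+1)^{-1/2}T(f)\xi\|\le C_f$. Differentiating $e^{isH}T(f)\xi=T(f(\cdot-s))\xi$ gives $HT(f)\xi=iT(f')\xi$. Therefore
$$\|T(f)\xi\|^2=\big\langle(H+1)^{-1/2}T(f)\xi,\,(H+1)^{-1/2}(T(f)+iT(f'))\xi\big\rangle\le C_f(C_f+C_{f'}).\tag{15}$$

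Take chambers $H_n$ whose lengths tend to infinity, with vectors $\xi_n$. By (14) and Lemma 6.1, a subsequence of their vector states converges in norm on every $\mathcal A(I)$. The limit $\varphi$ is locally normal and translation invariant. For local $x$,
$$\varphi(x^*\tau_sx)=\lim_n\langle x\xi_n,e^{isH_n}x\xi_n\rangle.$$
By Lévy's theorem, this is the Fourier transform of a measure on $[0,\infty)$. So $\varphi$ is a ground state. By (15), the first moments (14) pass to the limit. Thus $\varphi(T(f))=\int f$, and $\varphi\ne\omega$. ∎

For the rest of Section 6, assume that $\omega$ is the only ground state. Let $R_0>0$ be an upper bound for the lengths of chambers.

### 6.3. The piston

Let $\mathcal P$ be the set of positive smooth functions on $\mathbb R$ that equal $F_*$ outside a compact set. These are strictly positive vector fields on $S^1$. Put
$$\hat T(F)=T(F)+\sigma(F)-\sigma(F_*),$$
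with the difference taken under the integral sign. By (6), $U(\gamma)\hat T(F)U(\gamma)^*=\hat T(\gamma_*F)$ for $\gamma\in\mathrm{Diff}_c(\mathbb R)$.

**Proposition 6.3.** *Let $I$ be an interval and $X=X^*\in\mathcal A(I)'$, and put $\ell(F)=\int_Idt/F$. Let $F_0,F\in\mathcal P$ satisfy $F-F_0\in C_c^\infty(I)$ and $\ell(F)\ge\ell_0:=\ell(F_0)$. Then*
$$\inf\operatorname{spec}(\hat T(F_0)+X)\le\inf\operatorname{spec}(\hat T(F)+X)+R_0^2/\ell_0.$$

The error term does not depend on $X$ or $F$.

*Proof.* Two such fields $F$ with the same $\ell(F)$ are conjugate under $\mathrm{Diff}_c(I)$, as one sees by matching their flow coordinates. The implementing unitary commutes with $X$. So $\inf\operatorname{spec}(\hat T(F)+X)$ is a function $E(\ell(F))$ of the length alone.

The function $E$ is continuous and bounded below on $[\ell_0,\infty)$. To see this, take $\chi\in C_c^\infty(I)$ with $0\le\chi\le1$ and $\chi=1$ on a subinterval, and put $F_s=(1-s\chi)F_0$. Then $s\mapsto\ell(F_s)$ is a homeomorphism of $[0,1)$ onto $[\ell_0,\infty)$. The operator $T(F_1)$ is bounded below, by (5), Möbius covariance and a partition of unity. So $\inf\operatorname{spec}(T(F_s)+X)$ is finite and concave for $s\le1$. The scalar $\hat T(F_s)-T(F_s)$ is continuous and bounded below on $[0,1)$.

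For each pressure $p>0$, let $\ell_p$ attain the minimum
$$\hat E(p)=\min_{\ell\ge\ell_0}\big(E(\ell)+p\ell\big).$$
We claim that
$$\ell_p\le\max(\ell_0,R_0/\sqrt p).\tag{16}$$
Suppose $\ell_p>\ell_0$. Take $F$ with $\ell(F)=\ell_p$, and put $R=\sqrt p\,\ell_p$. Choose $\gamma\in\mathrm{Diff}_c(\mathbb R)$ with $\gamma I=I_R$ and $\gamma'=\sqrt p/F$ on $I$. Define
$$H=p^{-1/2}\Big(U(\gamma)(\hat T(F)+X)U(\gamma)^*-E(\ell_p)\Big).$$
This operator has the first two properties of a chamber. For $h\in C_c^\infty(I_R)$ with $h>-1$, the field $F^h=(1+h\circ\gamma)F$ satisfies
$$\ell(F^h)=\ell_p-p^{-1/2}\int\frac h{1+h},$$
$$U(\gamma)(\hat T(F^h)+X)U(\gamma)^*=E(\ell_p)+\sqrt p\,\big(H+T(h)+\sigma(1+h)\big).$$
If $h\le0$ or $h$ is small, then $\ell(F^h)\ge\ell_0$, and the minimality of $\ell_p$ gives exactly (13). So $H$ is a chamber of length $R$. Hence $R\le R_0$, which proves (16).

The function $\hat E$ is concave, with $\hat E'(p)=\ell_p$ almost everywhere and $\hat E(0+)=\inf E$. Put $p_0=R_0^2/\ell_0^2$. Then $\ell_{p_0}=\ell_0$ by (16), and
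$$E(\ell_0)+\frac{R_0^2}{\ell_0}=\hat E(p_0)\le\inf E+\int_0^{p_0}\frac{R_0}{\sqrt p}\,dp=\inf E+\frac{2R_0^2}{\ell_0}.\qquad∎$$

### 6.4. Finite index

**Proposition 6.4.** *If $\omega$ is the only ground state, then $\mathcal A$ is completely rational.*

*Proof.* First, $\mathcal A$ is strongly additive. Otherwise Theorem C, applied to $\omega$, gives a realization with $d=1$, and $\omega_{\mathcal B}\circ\alpha_a\circ\iota$ is another ground state for $a\ne0$.

Let $I_1,I_2$ be intervals with disjoint closures, and choose intervals $K_j\Subset I_j$. Let $O\subset\tilde O$ be the complements in $S^1$ of $\bar I_1\cup\bar I_2$ and of $\bar K_1\cup\bar K_2$, respectively. Put
$$N=\mathcal A(O),\qquad M=(\mathcal A(I_1)\vee\mathcal A(I_2))',\qquad\tilde N=\mathcal A(\tilde O).$$
We must show that $[M:N]<\infty$.

*An energy comparison.* Choose a smooth function $0\le\chi\le1$ that vanishes near $\bar K_1\cup\bar K_2$ and has $1-\chi\in C_c^\infty(I_1\cup I_2)$. Apply Proposition 6.3 first in $I_1$ and then in $I_2$, to pass from $F_*$ to
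$$F_\varepsilon=(\chi+\varepsilon(1-\chi))^2F_*.$$
As $\varepsilon\to0$, the scalars $\hat T(F_\varepsilon)-T(F_\varepsilon)$ stay bounded, and $T(F_\varepsilon)\to S:=T(\chi^2F_*)$ on $\mathcal H^\infty$. So there is a constant $C$ such that
$$S+X\ge\inf\operatorname{spec}(L_0+X)-C\qquad\text{for all }X=X^*\in M.\tag{17}$$
The operator $S$ is affiliated with $\tilde N$.

*A normal conditional expectation.* By the split property, $\tilde N$ is injective. So there is a conditional expectation $\Phi:B(\mathcal H)\to\tilde N$, which need not be normal. Put $\psi=\omega\circ\Phi$. Compress (17) by the spectral projection $p_r\in\tilde N$ of $S$ for $[-r,r]$, and apply $\psi$. As $r\to\infty$, $\psi(p_r)\to1$ and $\psi(p_rS)\to\omega(S)=0$. Hence
$$\psi(X)\ge\inf\operatorname{spec}(L_0+X)-C.$$

Let $x_n\in M$ decrease to $0$, and let $\lambda>0$. Since $L_0$ has compact resolvent, $\inf\operatorname{spec}(L_0-\lambda x_n)\to0$. Taking $X=-\lambda x_n$ gives $\lim_n\psi(x_n)\le C/\lambda$. As $\lambda$ is arbitrary, $\psi$ is normal on $M$. The state $\omega$ is faithful and normal on $\tilde N$, so $\Phi|_M$ is normal.

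For $x\in M$, the bimodule property shows that $\Phi(x)$ commutes with the algebras of the four arcs of $\tilde O\setminus\bar O$. The algebra $\tilde N$ is the tensor product of the algebras of its two arcs. Strong additivity and Haag duality, applied in each tensor factor, identify this relative commutant with $N$. Thus $\Phi|_M$ is a normal conditional expectation onto $N$.

*The index.* Strong additivity gives $N'\cap M=\mathbb C$, so this expectation is faithful. A diffeomorphism exchanging $O$ and $I_1\cup I_2$ carries $N\subset M$ to $M'\subset N'$. So the latter inclusion also has a faithful normal conditional expectation.

For an irreducible inclusion, normal faithful semifinite operator-valued weights are unique up to a scalar [Ha, §6]. The dual weight $(\Phi|_M)^{-1}:N'\to M'$ is therefore a multiple of a conditional expectation. Its value at 1 is finite, and this value is the index $[M:N]$ [Ko]. ∎

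## 7. Proofs of Theorems A, B and D

**Proof of Theorem A.** The implication 1⇒2 is in [KLM], and 2⇒3⇒4 is trivial. If 5 fails, there is a pure ground state other than $\omega$, by Section 2. Theorem C then gives a realization with $d\ge1$, and Proposition 5.1 shows that 4 fails. Finally, 5⇒1 is Proposition 6.4. ∎

**Proof of Theorem B.** We use induction on $\lfloor c_{\mathcal A}\rfloor$. If $\mathcal A$ is completely rational, take $d=0$ and $\mathcal R=\mathcal A$. Otherwise, Theorems A and C give a realization $\iota$ in $\mathcal F_d\otimes\mathcal C$ with $d\ge1$. By (2), $0\le c_{\mathcal C}\le c_{\mathcal A}-1$. By induction, $\mathcal C$ has a realization $\iota'$ in $\mathcal F_{d'}\otimes\mathcal R$ with $\mathcal R$ completely rational. Then $(\mathrm{id}\otimes\iota')\circ\iota$ is a realization of $\mathcal A$ in $\mathcal F_{d+d'}\otimes\mathcal R$. The assertion about strongly additive nets is Lemma 4.8. ∎

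**Proof of Theorem D.** Write $c=1+24\pi\kappa^2$ with $\kappa\ge0$. The net $\mathrm{Vir}_c$ has realizations $\iota_\pm$ in $\mathcal F_1$ with background charges $\pm\kappa$ [BSM]. The states $\omega\circ\alpha_q\circ\iota_\pm$ are pure ground states with $e=q^2/2$; these are the states of [T18].

*Uniqueness.* We follow the strategy suggested in [T18, §5]. In a pure ground state, the vectors $T^\pi(f_1)\cdots T^\pi(f_n)\Omega$ span a translation invariant space $\mathcal D$ of smooth vectors of $P$. So $\overline{\mathcal D}$ reduces $P$, and $\mathcal D$ is a core for the restriction. By Proposition 3.1, $\overline{\mathcal D}$ reduces every $T^\pi(f)$. Hence $\mathcal D$ is dense and is a core for each $T^\pi(f)$. The correlation functions therefore determine the state.

Take two pure ground states with the same $e$. Suppose that their $m$-point functions agree for all $m<n$, where $n\ge2$. Let $W(s)$ be the difference of their values of
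$$\langle\Omega,T^\pi(f_1)\cdots T^\pi(f_{n-1})T^\pi(f_n(\cdot-s))\Omega\rangle.$$
By (3) and the induction hypothesis, $W$ does not change when the last factor is moved to the front. So $W$ is the Fourier transform of a finite measure supported both in $[0,\infty)$ and in $(-\infty,0]$. It is therefore constant. By clustering it tends to $0$ as $s\to\infty$, so $W=0$.

*The dual net.* Let $(c,e)\ne(1,0)$. Then $d\ge1$ in Theorem C, because either $e>0$ or $\mathrm{Vir}_c$ is not strongly additive [BSM]. Choose a unit vector $u\in\mathbb R^d$ with $v=qu$, and put $\kappa'=\langle w,u\rangle$. By (2), $|\kappa'|\le|w|\le\kappa$. If $|\kappa'|=\kappa$, then $d=1$ and $c_{\mathcal C}=0$, so $\mathcal C$ is trivial and $\mathcal B\cong\mathcal F_1$.

Suppose instead that $|\kappa'|<\kappa$. Write $\kappa'=\lambda\kappa+(1-\lambda)(-\kappa)$ with $0<\lambda<1$. By (1) and (11),
$$i[T^\pi(f),J_u(g)]=-J_u(fg')-q\int fg'-\kappa'\int f'g'.$$
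The same relation holds for the current $J$ of $\mathcal F_1$ in the representations $\alpha_q\circ\iota_\pm$, with $\pm\kappa$ in place of $\kappa'$.

Let $W_0,W_+,W_-$ be the correlation functions of $n$ stress tensors and one current in these three representations. The correlation functions of the stress tensor alone coincide, by uniqueness. The induction above, with the current as the factor that is moved, now shows that $W_0=\lambda W_++(1-\lambda)W_-$.

Let $Y_\pm$ be the isometries identifying $\mathcal K$ with the cyclic subspaces of $\alpha_q\circ\iota_\pm$ in Fock space. We have shown that
$$J_u(g)\Omega=\lambda Y_+^*J(g)\Omega+(1-\lambda)Y_-^*J(g)\Omega.$$
Since $\|J_u(g)\Omega\|=\|J(g)\Omega\|$, strict convexity of the norm gives $Y_+^*J(g)\Omega=Y_-^*J(g)\Omega$. Take $g=f'$ and pair with $T^\pi(f)\Omega$. This gives $2\kappa\|J(f')\Omega\|^2=0$, a contradiction.

*The current net.* Let $\varphi\neq\omega$ be a pure ground state of $\mathcal F_1$. Theorem C and (2) give $d=1$, $w=0$ and $\mathcal C$ trivial. By Lemma 4.8, $Y$ is an isometry of Fock space commuting with the Möbius group. It is unitary, since the eigenspaces of $L_0$ are finite-dimensional. It acts by $\pm1$ on the one-dimensional real space $E_1$. By the uniqueness principle of Section 4.2, $\iota(J(f))=\pm J(f)$. Hence $\varphi=\omega\circ\alpha_{\pm v}$. ∎
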